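\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\qed}{\hfill{\bf Q.E.D.}\medskip}
\newcommand{\op}[1]{\|#1\|_{op}}

\begin{document}

\begin{center}
{\Large\bf Connections with torsion and $Spin(7)$ structures\\[1mm] with prescribed Lee form}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that any 1-form on a $Spin(7)$ manifold, compact or not, is the Lee form of a smooth $Spin(7)$ structure arbitrarily near the given one in the H\"older topology $C^{1/2}$. The exponent $1/2$ cannot be raised. Hence every $Spin(7)$ structure is homotopic to a balanced one, and on every $Spin(7)$ manifold both Killing spinor equations can be solved with any prescribed dilaton. We determine the scalar curvatures of the compact solutions. The proof exhibits Dirac operators with torsion as limits of Riemannian Dirac operators. It also yields metrics with harmonic spinors on all compact spin manifolds of dimension 4 and 5.
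\\[4mm]
{\bf Running title:} $Spin(7)$ structures with prescribed Lee form
\\[1mm]
{\bf MS classification:} 53C25; 53C27; 58J05; 81T30
\end{abstract}

\section{Introduction}

A supersymmetric string background with 3-form flux carries a spinor field $\psi\ne0$ which satisfies the Killing spinor equations \cite{St}
\begin{equation}\label{ks1}
\nabla\psi=0,
\end{equation}
\begin{equation}\label{ks2}
\Big(d\Psi-\frac12T\Big)\cdot\psi=0.
\end{equation}
Here $\nabla$ is a metric connection whose torsion is the 3-form $T$, and the function $\Psi$ is the dilaton.

For $SU(n)$ and $G_2$ structures the first equation already imposes differential conditions \cite{St,FI}. Dimension 8 is exceptional. Ivanov \cite{Iv} proved that every $Spin(7)$ structure $\Phi$ is preserved by exactly one connection with skew-symmetric torsion, and he computed the torsion and the scalar curvature from $\Phi$. Thus (\ref{ks1}) is unobstructed on a $Spin(7)$ manifold. Friedrich \cite{Fr} showed that, under mild assumptions, this property singles out $Spin(7)$. The curvature of the connection is studied further in \cite{IP}.

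The second equation is not automatic. By \cite{Iv}, it holds precisely when the Lee form of $\Phi$ is $\theta=-\frac{12}{7}d\Psi$. This is a nonlinear first order system for $\Phi$. For constant dilaton it says that $\Phi$ is \emph{balanced}, $\theta=0$, or equivalently that the unit spinor defining $\Phi$ is harmonic.

Compact balanced structures are known from special constructions. They include Joyce's parallel structures \cite{J}, circle bundles and products \cite{Ca,Iv}, and nilmanifolds \cite{FIUV,BMM}. Hitchin \cite{Hi} found a metric with a harmonic spinor on every compact spin 8-manifold but, as pointed out in \cite{BMM}, little is known about the zeros of such spinors. To our knowledge it was not known whether every $Spin(7)$ manifold carries a solution to both equations.

In this paper we show that it does, and that the Lee form can be prescribed at will. Manifolds are connected and have no boundary, and all structures are smooth. The H\"older topologies are recalled in Section 2. The main result is

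\begin{thm}\label{main}
Let $(M,g,\Phi)$ be an 8-dimensional $Spin(7)$ manifold and let $\alpha$ be an arbitrary 1-form on $M$.

i). Every neighbourhood of $\Phi$ in the strong $C^{1/2}$ topology contains a $Spin(7)$ structure $(g',\Phi')$ with Lee form $\alpha$. Consequently, there are a $g'$-metric connection $\nabla'$ with skew-symmetric torsion $T'$ and a unit spinor $\phi'$ defining $\Phi'$ such that
\begin{equation}\label{mainf}
\nabla'\phi'=0,\qquad T'\cdot\phi'=-\frac76\,\alpha\cdot\phi',\qquad
T'=-\delta'\Phi'-\frac76*'(\alpha\wedge\Phi').
\end{equation}
In particular, $\Phi$ is homotopic to a balanced structure, and (\ref{ks1}), (\ref{ks2}) have a solution on $M$ for every prescribed dilaton $\Psi$.

ii). The exponent is optimal. For $\gamma>1/2$, the structures with Lee form $\alpha$ form a closed nowhere dense subset of the space of $Spin(7)$ structures with the weak $C^\gamma$ topology.

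iii). Let $M$ be compact. A smooth function $s$ is the Riemannian scalar curvature of a solution to (\ref{ks1}), (\ref{ks2}), for some dilaton, if and only if either $s$ is negative somewhere, or $s\equiv0$ and $M$ carries a parallel $Spin(7)$ structure.
\end{thm}

The existence statement of \cite[Theorem 1.1]{Iv}, which we use, is the case $\alpha=\theta$, $\Phi'=\Phi$. Part i) says that the Clifford action of the torsion on the parallel spinor, which is computed there, may be chosen in advance. Part iii) is a converse to the scalar curvature formula of \cite{Iv}. As in that paper, no condition is imposed on $dT$.

The proof trades torsion for oscillations of the metric. We show that, in every dimension $n\ge3$ and for every compactly supported 3-form $H$, the operator $D^g+H\cdot$ is a limit of Riemannian Dirac operators of metrics converging to $g$ in $C^{1/2}$. In dimension 8 a suitable $H$ solves our problem algebraically. Linear elliptic theory then turns the approximate solution into an exact one.

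The oscillations are modelled on Nash's spirals \cite{Na} and belong to the circle of ideas of convex integration \cite{Gr,EM}. The closest result of this kind known to us is the $h$-principle of Crowley and Nordstr\"om for coclosed $G_2$ structures \cite{CN}. The local mechanism was seen by Downes, Levitin and Vassiliev \cite{DLV}, who found that a perturbation of the flat 3-torus shifts the zero eigenvalue of the Dirac operator at second order. Our treatment of the cokernel is in the spirit of Colin de Verdi\`ere's transversality argument \cite{CdV}.

In Section 7 we obtain a topological criterion for the solvability of the Killing spinor equations in dimension 8. In the last section we apply the method to the conjecture of B\"ar and Dahl \cite{BD} that every compact spin manifold of dimension $n\ge3$ has a metric with a harmonic spinor. The conjecture is known for $n=3$ \cite{Ba} and for $n\ge6$ \cite{Hi,Ba,CSS}. We prove it for $n=4,5$, the two cases recorded as open in \cite{Lo}.

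\section{General properties of $Spin(7)$ manifolds}

We fix the conventions and collect the known facts which we need.

A $Spin(7)$ structure on an 8-manifold is a 4-form which, in suitable local coframes, reads
\begin{align}\label{phi}
\Phi={}&e_{0123}+e_{0145}+e_{0167}+e_{0246}-e_{0257}-e_{0347}-e_{0356}\\
&+e_{4567}+e_{2367}+e_{2345}+e_{1357}-e_{1346}-e_{1247}-e_{1256}.\nonumber
\end{align}
It determines a metric $g$, an orientation and a spin structure. We identify vectors and 1-forms by $g$. The \emph{Lee form} is
\begin{equation}\label{lee}
\theta=-\frac17*(*d\Phi\wedge\Phi).
\end{equation}
The structure is \emph{parallel} if $d\Phi=0$, and then $g$ is Ricci flat.

We use real spinors and the convention $X\cdot X=-|X|^2$. In dimension 8 the spinor bundle is $S=S_+\oplus S_-$, and both summands have rank 8. A unit section $\psi$ of $S_+$ defines the $Spin(7)$ structure
$$\Phi_\psi(X,Y,Z,V)=-\langle (X\wedge Y\wedge Z\wedge V)\cdot\psi,\psi\rangle$$
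with metric $g$, and $\Phi=\Phi_\phi$ for a unit section $\phi$ (see \cite{LM}).

The map $\beta\mapsto\beta\cdot\phi$ is an isometry of $T^*M$ onto $S_-$. Each of the fourteen signed monomials in (\ref{phi}) acts on $\phi$ as $-1$, and seven of them contain $e_0$. Since $Spin(7)$ is transitive on unit vectors, we get
\begin{equation}\label{alg}
(i_\beta\Phi)\cdot\phi=7\,\beta\cdot\phi,\qquad \beta\in T^*M.
\end{equation}
In particular, every section of $S_-$ has the form $H\cdot\phi$ for a 3-form $H$.

The next statement is contained in Theorem 1.1, Proposition 4.1 and Section 7.1 of \cite{Iv}. The symbol $D^g$ denotes the Riemannian Dirac operator.

\begin{thm}[\cite{Iv}]\label{iv}
A $Spin(7)$ structure $\Phi=\Phi_\phi$ is preserved by a unique metric connection $\nabla$ with skew-symmetric torsion. The torsion is $T=-\delta\Phi-\frac76*(\theta\wedge\Phi)$, and
\begin{equation}\label{dir}
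\nabla\phi=0,\qquad T\cdot\phi=-\frac76\,\theta\cdot\phi,\qquad D^g\phi=\frac78\,\theta\cdot\phi,
\end{equation}
\begin{equation}\label{scal}
Scal^g=\frac{49}{18}\|\theta\|^2-\frac1{12}\|T\|^2+\frac72\delta\theta.
\end{equation}
The structure $(e^{2f}g,e^{4f}\Phi)$ has Lee form $\theta+4\,df$.
\end{thm}

The chiral components of a solution to (\ref{ks1}), (\ref{ks2}) are again solutions, and they have constant length. We may therefore take the spinor to be a unit section of $S_+$, for one of the two orientations. By (\ref{dir}), such solutions correspond to the $Spin(7)$ structures with
\begin{equation}\label{ks}
\theta=-\frac{12}{7}\,d\Psi.
\end{equation}

Finally, fix a locally finite family of compact coordinate balls $B_i$ whose interiors cover $M$. The \emph{weak} $C^\gamma$ topology is that of $C^\gamma$ convergence on each $B_i$. The basic \emph{strong} $C^\gamma$ neighbourhoods of $\Phi$ are given by $\|\Phi'-\Phi\|_{C^\gamma(B_i)}<\epsilon_i$ for all $i$, where the $\epsilon_i>0$ are arbitrary. The two topologies agree when $M$ is compact. Structures in a small strong $C^0$ neighbourhood of $\Phi$ are homotopic to $\Phi$. For compactly supported sections we write $\|\cdot\|_{1/2}$ for the largest of the $C^{1/2}(B_i)$ norms.

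\section{Deformations of the metric and the Dirac operator}

Let $(M^n,g)$ be a Riemannian spin manifold with spinor bundle $S$. Let $A$ be an automorphism of $TM$ homotopic to the identity, and define a metric $g_A$ by $g_A(AX,AY)=g(X,Y)$. The map $A$ carries oriented $g$-orthonormal frames to oriented $g_A$-orthonormal frames. We use it to regard $S$ as the spinor bundle of $g_A$. A form $\beta$ then acts for $g_A$ as $A^*\beta$ acts for $g$. We denote by $D_A$ the Dirac operator of $g_A$, acting on $S$.

Let $e_1,\dots,e_n$ be a local oriented $g$-orthonormal frame. Put $E_i=Ae_i$ and $[E_i,E_j]=\sum_kc_{ijk}E_k$. In the trivialization of $S$ given by the frame,
\begin{equation}\label{DA}
D_A\psi=\sum_ie_i\cdot\Big(E_i(\psi)+\frac12({\rm div}\,E_i)\psi\Big)
+\frac18\sum_{i,j,k\ {\rm distinct}}c_{ijk}\,e_i\cdot e_j\cdot e_k\cdot\psi,
\end{equation}
where the divergence refers to the volume form of $g_A$. Indeed, $D_A=\sum e_i\cdot E_i+\frac14\sum\Gamma_{ijk}\,e_i\cdot e_j\cdot e_k$ with $\Gamma_{ijk}=g_A(\nabla^{g_A}_{E_i}E_j,E_k)$. The terms with a repeated index give the divergence. The Koszul formula $2\Gamma_{ijk}=c_{ijk}-c_{jki}+c_{kij}$ gives the last sum.

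For a first order operator $P$ on spinors, let $\op P$ be the least constant such that
$$|P\psi|\le\op P\,\big(|\psi|+|\nabla^g\psi|\big)$$
holds pointwise for all $\psi$. It controls the norm of $P:W^{1,p}\to L^p$.

In dimension 8 these notions reduce our problem to a linear equation. For a nowhere vanishing section $\psi$ of $S_+$ put
\begin{equation}\label{F}
\Phi(A,\psi)=|\psi|^{8/7}\,(A^{-1})^*\Phi_{\psi/|\psi|}.
\end{equation}
This is a $Spin(7)$ structure. Its value at a point is a smooth function of the values of $A$ and $\psi$ at that point, and $\Phi(1,\phi)=\Phi$.

\begin{pro}\label{lin}
If $D_A\psi=\frac78(A^*\alpha)\cdot\psi$ on an open set, then the Lee form of $\Phi(A,\psi)$ equals $\alpha$ on that set.
\end{pro}
{\bf Proof.} Put $l=\log|\psi|$ and $\psi_1=e^{-l}\psi$. The structure $(A^{-1})^*\Phi_{\psi_1}$ has metric $g_A$ and spinor $\psi_1$, and
$$D_A\psi_1=A^*\Big(\frac78\alpha-dl\Big)\cdot\psi_1.$$
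By (\ref{dir}), its Lee form is $\alpha-\frac87dl$. Multiplication of the 4-form by $e^{8l/7}$ adds $\frac87dl$ to the Lee form. \qed

\section{Dirac operators with torsion as limits}

In this section $(M^n,g)$ is a Riemannian spin manifold with $n\ge3$. A \emph{family} is an object which depends continuously, in the $C^\infty$ topology, on a parameter $b$ in a compact subset of $\R^m$. All estimates are uniform in $b$, and we omit $b$ from the notation.

We begin with a family of 3-forms
\begin{equation}\label{elem}
H=h\,dx^1\wedge dx^2\wedge dx^3
\end{equation}
in an oriented chart whose domain $O$ is a ball. We assume that the functions $h$ are supported in a fixed compact subset of $O$, and we fix $\chi\in C_c^\infty(O)$ equal to 1 on that subset.

\begin{lem}\label{step}
There is a constant $\kappa$, depending only on $g$, the chart, $\chi$ and the family $h$, with the following property. Let $A$ be a family of automorphisms with $|A-1|\le\frac12$, and let $0<\sigma\le1$. For all sufficiently large $\lambda$ there is a family $A'$, with $\det A'=\det A$ and $A'=A$ outside ${\rm supp}\,\chi$, such that
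\begin{equation}\label{est}
|A'-A|\le\kappa(\sigma/\lambda)^{1/2},\qquad |\nabla^g(A'-A)|\le\kappa(\sigma\lambda)^{1/2},
\end{equation}
\begin{equation}\label{conv}
\op{D_{A'}-D_A-\sigma(A^*H)\cdot}\longrightarrow0\qquad\mbox{as }\lambda\to\infty.
\end{equation}
\end{lem}
{\bf Proof.} Apply the Gram--Schmidt process for $g$ to $A^*dx^1,\dots,A^*dx^n$. This gives an oriented orthonormal frame $e_1,\dots,e_n$ on $O$ with
$$A^*dx^1=\mu\,e_1,\qquad A^*(dx^1\wedge dx^2\wedge dx^3)=\nu\,e_1\wedge e_2\wedge e_3.$$
On ${\rm supp}\,\chi$ the functions $\mu,\nu$ lie between positive constants which do not depend on $A$. The frame $E_i=Ae_i$ satisfies $E_i(x^1)=\mu\delta_{i1}$.

Put $\tau=(\sigma/\lambda)^{1/2}$, $t=\lambda x^1$ and $u=2\nu h/\mu$. Let $B$ be the endomorphism which vanishes on $e_i$ for $i\ne2,3$ and is given on ${\rm span}(e_2,e_3)$ by
$$B=\tau\chi\cos t\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\tau u\sin t\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
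We set $C=\exp B$ and $A'=AC$. Since $B$ is trace-free, $\det A'=\det A$.

Regard $B$ and $C$ as functions of $(x,t)$, and denote $\partial_t$ by a dot. The symbol $O(\tau)$ stands for a quantity bounded by $\tau$ times a constant, which may depend on $A$ but not on $\lambda$. The norms of $C-1$ and $\dot C$ are at most $\tau$ times a constant independent of $A$. The $x$-derivatives of $A(C-1)$ at fixed $t$ are $O(\tau)$, hence smaller than $\lambda\tau$ for large $\lambda$. This proves (\ref{est}).

To prove (\ref{conv}) we compare (\ref{DA}) for the frames $E_i$ and $E'_i=A'e_i=\sum_jC_{ji}E_j$. We have $E'_1=E_1$, while $E'_2,\dots,E'_n$ annihilate $t$. Therefore
\begin{equation}\label{dC}
E_i(C)=\delta_{i1}\lambda\mu\dot C+O(\tau),\qquad E'_i(C)=\delta_{i1}\lambda\mu\dot C+O(\tau).
\end{equation}
The first order coefficients in (\ref{DA}) change by $O(\tau)$. The two metrics have the same volume form and $C_{1i}=\delta_{1i}$ is constant, so
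$${\rm div}\,E'_i=\sum_j\big(C_{ji}\,{\rm div}\,E_j+E_j(C_{ji})\big)={\rm div}\,E_i+O(\tau).$$
Put $Z=C^{-1}\dot C$. Expanding $[E'_i,E'_j]$ and using (\ref{dC}), we find
$$c'_{ijk}=c_{ijk}+\lambda\mu\big(\delta_{i1}Z_{kj}-\delta_{j1}Z_{ki}\big)+O(\tau).$$
The entries $Z_{kj}$ vanish unless $j,k\in\{2,3\}$. Hence (\ref{DA}) gives, in the norm $\op\cdot$,
\begin{equation}\label{diff}
D_{A'}-D_A=\frac{\lambda\mu}4\,(Z_{32}-Z_{23})\,e_1\cdot e_2\cdot e_3+O(\tau).
\end{equation}
Now $Z=\dot B-\frac12[B,\dot B]+O(\tau^3)$, and $\dot B$ is symmetric. Since $\chi u=u$, we have on ${\rm span}(e_2,e_3)$
$$[B,\dot B]=2\tau^2u\,(\cos^2t+\sin^2t)\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Thus $Z_{32}-Z_{23}=2\tau^2u+O(\tau^3)$. As $\lambda\tau^2=\sigma$, the right hand side of (\ref{diff}) equals
$$\frac12\sigma\mu u\,e_1\cdot e_2\cdot e_3+O(\tau)=\sigma(A^*H)\cdot{}+O(\tau).$$
This proves (\ref{conv}). \qed

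One oscillation is bounded, but not small, in $C^{1/2}$. To reach this exponent we distribute $H$ over many widely separated frequencies.

\begin{thm}\label{approx}
Let $H$ be a family of 3-forms supported in a fixed compact subset of an open set $U\subset M$. There is a compact set $K'\subset U$ containing that subset, with the following property. For every $\epsilon>0$ there is a family $A$ of automorphisms of $TM$, with $\det A=1$ and $A=1$ outside $K'$, such that
$$\|A-1\|_{1/2}<\epsilon,\qquad \op{D_A-D^g-H\cdot}<\epsilon.$$
\end{thm}
{\bf Proof.} Using a partition of unity and reordering coordinates, we write $H=H_1+\dots+H_q$, where each $H_l$ has the form (\ref{elem}) in an oriented chart contained in $U$. Let $K'$ be the union of the supports of the corresponding functions $\chi$, and let $\kappa$ be the largest of the constants in Lemma \ref{step}. The constants $c_1,c_2$ below depend only on these data.

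Fix an integer $N$. Let $H_{(1)},\dots,H_{(qN)}$ be a list in which each $H_l$ occurs $N$ times. Starting from $A_0=1$, we obtain $A_j$ from $A_{j-1}$ by Lemma \ref{step}, applied to $H_{(j)}$ with $\sigma=1/N$ and $\lambda=\lambda_j$. We choose the $\lambda_j$ successively, so large that $\lambda_1\ge1$, $\lambda_j\ge4\lambda_{j-1}$, and the norm in (\ref{conv}) is less than $\epsilon/(2qN)$. By (\ref{est}),
\begin{equation}\label{sup}
|A_j-1|\le2\kappa\lambda_1^{-1/2}.
\end{equation}
So the hypothesis of the lemma persists if $\lambda_1$ is large.

Put $A=A_{qN}$. Since $H=\frac1N\sum_jH_{(j)}$, we have
$$\op{D_A-D^g-H\cdot}\le\frac\epsilon2+\frac1N\sum_{j=1}^{qN}\op{(A_{j-1}^*H_{(j)}-H_{(j)})\cdot}
\le\frac\epsilon2+c_1\lambda_1^{-1/2}.$$

Let $x,y$ be points of one of the balls $B_i$, at coordinate distance $d$. From (\ref{est}) we get
$$|A(x)-A(y)|\le c_2N^{-1/2}\sum_j\min\big(\lambda_j^{-1/2},\,\lambda_j^{1/2}d\big)\le4c_2N^{-1/2}d^{1/2}.$$
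For the last inequality, sum separately over $\lambda_j\le1/d$ and over $\lambda_j>1/d$. Each part is dominated by a geometric series with ratio $\frac12$ and largest term $d^{1/2}$. In view of (\ref{sup}), the theorem follows by taking first $N$ and then $\lambda_1$ large. \qed

\section{Proof of Theorem \ref{main} part i)}

We work with $p=16$, so that $W^{1,p}$ embeds continuously in $C^{1/2}$ in dimension 8. It is enough to construct $\Phi'$ with Lee form $\alpha$. The other assertions then follow from Theorem \ref{iv} and (\ref{ks}).

\subsection{The compact case}

An element of the kernel of an elliptic operator may disappear under a small perturbation. The next lemma recovers it with the help of finitely many parameters. The space $F$ is needed only in Section 8.

\begin{lem}\label{fix}
Let $P:\mathcal X\to\mathcal Y$ be a Fredholm operator between real Banach spaces, and let $P\psi_0=0$, $\psi_0\neq0$. Let $L_1,\dots,L_m:\mathcal X\to\mathcal Y$ be bounded operators and $F\subset\mathcal Y$ a finite dimensional subspace. Suppose that the $L_i\psi_0$ are linearly independent and
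$$\mathcal Y={\rm Im}\,P\oplus{\rm span}(L_1\psi_0,\dots,L_m\psi_0)\oplus F.$$
Put $P_b=P+\sum b_iL_i$. Then there are $r,c,\epsilon_0>0$ with the following property. If $Q_b$, $|b|\le r$, are bounded operators depending norm-continuously on $b$, and $\|Q_b-P_b\|\le\epsilon\le\epsilon_0$, then
$$Q_b(\psi_0+\xi)\in F$$
for some $b$ and some $\xi\in\mathcal X$ with $\|\xi\|\le c\epsilon$.
\end{lem}
{\bf Proof.} Let $\mathcal X_0$ be a closed complement of $\ker P$. The operator
$$\Lambda:\mathcal X_0\times\R^m\times F\to\mathcal Y,\qquad
\Lambda(\xi,a,y)=P\xi+\sum a_iL_i\psi_0-y,$$
is an isomorphism. Choose $r$ and $\epsilon_0$ so small that
$$\Lambda_b(\xi,a,y)=\Lambda(\xi,a,y)+(Q_b-P)\xi$$
is invertible with $\|\Lambda_b^{-1}\|\le2\|\Lambda^{-1}\|$ for $|b|\le r$. The triple
$$(\xi_b,a_b,y_b)=-\Lambda_b^{-1}(Q_b-P_b)\psi_0$$
is continuous in $b$. Its norm is at most $c\epsilon$, where $c=2\|\Lambda^{-1}\|\,\|\psi_0\|$. Decrease $\epsilon_0$ so that $c\epsilon_0\le r$. By Brouwer's theorem, $a_b=b$ for some $b$. For this $b$ we have $\sum(a_b)_iL_i\psi_0=P_b\psi_0$, and the defining equation becomes $Q_b(\psi_0+\xi_b)=y_b$. \qed

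Let $M$ be compact. We put
\begin{equation}\label{P}
H_0=\frac18\,i_{\alpha-\theta}\Phi,\qquad P=D^g+H_0\cdot{}-\frac78\,\alpha\cdot{}.
\end{equation}
Formulas (\ref{alg}) and (\ref{dir}) give $P\phi=0$. The elliptic operator $P:W^{1,p}(S_+)\to L^p(S_-)$ is Fredholm, and its image has a complement with a basis of smooth sections. By (\ref{alg}), these sections are $H_1\cdot\phi,\dots,H_m\cdot\phi$ for some 3-forms $H_i$. So Lemma \ref{fix} applies with $\psi_0=\phi$, $L_i=H_i\cdot$ and $F=0$.

Apply Theorem \ref{approx} to the family $H_0+\sum b_iH_i$, $|b|\le r$. With the resulting automorphisms $A_b$ define
$$Q_b=D_{A_b}-\frac78(A_b^*\alpha)\cdot{}.$$
These operators are continuous in $b$, by (\ref{DA}). Both $\|A_b-1\|_{1/2}$ and $\op{Q_b-P_b}$ can be made as small as we wish. Lemma \ref{fix} gives a parameter $b$ and a section $\psi=\phi+\xi$ with $Q_b\psi=0$, where $\xi$ is arbitrarily small in $W^{1,p}$, hence in $C^{1/2}$.

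In particular $\psi$ has no zeros, and it is smooth by elliptic regularity. By Proposition \ref{lin}, $\Phi'=\Phi(A_b,\psi)$ has Lee form $\alpha$. The pointwise smooth map (\ref{F}) is continuous in $C^{1/2}$, so $\Phi'$ is arbitrarily $C^{1/2}$ close to $\Phi$. \qed

\subsection{The non-compact case}

Here there is no cokernel, and we solve the equation on larger and larger compact sets.

\begin{pro}\label{ext}
Let $M$ be non-compact, let $K\subset L$ be compact sets, and let $U\supset L$ be open and relatively compact. Suppose that $\theta=\alpha$ near $K$. For every $k$ and $\epsilon>0$ there is a $Spin(7)$ structure $\Phi'$, equal to $\Phi$ outside $U$, whose Lee form is $\alpha$ near $L$ and which satisfies
$$\|\Phi'-\Phi\|_{1/2}<\epsilon,\qquad\|\Phi'-\Phi\|_{C^k(K)}<\epsilon.$$
\end{pro}
{\bf Proof.} Choose an open set $\Omega\supset L$ with $\overline\Omega\subset U$, and $\rho\in C_c^\infty(U)$ equal to 1 on $\overline\Omega$. Define $P$ as in (\ref{P}), with $H_0$ replaced by $\rho H_0$. Then $P\phi=0$ on $\Omega$, and $\rho H_0$ has compact support in $U\setminus K$.

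We claim that
\begin{equation}\label{onto}
P:W_0^{1,p}(U,S_+)\longrightarrow L^p(\Omega,S_-)
\end{equation}
is onto. Let $G$ be a properly supported parametrix, $PG=1+R$ with $R$ smoothing. For $\eta\in L^p(\Omega)$, extended by zero, we have $P(\rho G\eta)=\eta+R\eta$ on $\Omega$. The operator $\eta\mapsto R\eta|_\Omega$ is compact. So the image of (\ref{onto}) contains a closed subspace of finite codimension, and is itself closed.

Suppose that $\eta\in L^{p/(p-1)}(\Omega)$ annihilates the image. Its extension by zero solves $P^*\eta=0$ on $U$, and hence on $M$. It is thus smooth, with compact support. The operator $PP^*$ has the scalar principal symbol of a Laplacian. By Aronszajn's theorem \cite{Ar}, a solution of $PP^*\eta=0$ which vanishes on a non-empty open set vanishes on all of $M$. Therefore $\eta=0$, and the claim is proved.

By the open mapping theorem, there is $c$ such that every $\eta$ has a preimage under (\ref{onto}) of norm at most $c\|\eta\|$. Successive approximation shows that the same holds, with the constant $2c$, for every operator within distance $1/(2c)$ of (\ref{onto}).

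Apply Theorem \ref{approx} to $\rho H_0$ and the open set $U\setminus K$, and put $Q=D_A-\frac78(A^*\alpha)\cdot$. We can make $\|A-1\|_{1/2}$ and $\op{Q-P}$ arbitrarily small. On $\Omega$ we have $Q\phi=(Q-P)\phi$. Hence there is $\xi$, arbitrarily small in $W_0^{1,p}(U)$, with $Q(\phi+\xi)=0$ on $\Omega$. It is smooth on $\Omega$.

The set $\Omega\setminus K'$ is a neighbourhood of $K$ which does not depend on the accuracy of the approximation. On it $A=1$ and $Q=P$, so that $P\xi=0$. Interior elliptic estimates show that $\xi$ is arbitrarily small in $C^k(K)$ as well. Fix $\rho'\in C_c^\infty(\Omega)$ equal to 1 near $L$. By Proposition \ref{lin}, $\Phi'=\Phi(A,\phi+\rho'\xi)$ has the required properties. \qed

Let a strong neighbourhood of $\Phi$ be given by numbers $\epsilon_i$. The forms of type (\ref{phi}) are a locally closed subset of $\Lambda^4T^*M$. After decreasing the $\epsilon_i$, we may therefore assume that a locally uniform limit of $Spin(7)$ structures in this neighbourhood is again of type (\ref{phi}).

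Take compact sets $K_0=\emptyset$, $K_j\subset{\rm int}\,K_{j+1}$, which exhaust $M$. Starting from $\Phi_0=\Phi$, we obtain $\Phi_{j+1}$ from $\Phi_j$ by Proposition \ref{ext}, with $K=K_j$, $L=K_{j+1}$ and $U={\rm int}\,K_{j+2}$. Only finitely many $B_i$ meet $K_{j+2}$, so we can arrange
$$\|\Phi_{j+1}-\Phi_j\|_{C^{1/2}(B_i)}<2^{-j-2}\epsilon_i\quad\mbox{for all }i,\qquad
\|\Phi_{j+1}-\Phi_j\|_{C^j(K_j)}<2^{-j}.$$
The sequence converges smoothly on compact sets. Its limit is a $Spin(7)$ structure in the given neighbourhood, with Lee form $\alpha$. This completes the proof of part i). \qed

\section{Proof of Theorem \ref{main} part ii)}

We may assume $\frac12<\gamma<1$. Let $\Phi_j$ be structures with Lee form $\alpha$ which converge to a $Spin(7)$ structure $\Phi$ in the weak $C^\gamma$ topology. By (\ref{lee}), each coordinate component of the Lee form is a finite sum of terms $a(\Phi)\,\partial_kv$. Here $v$ is a component of $\Phi$, and $a$ is a smooth function on the set of forms of type (\ref{phi}).

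Let $\zeta$ be a test function in a chart, and let $\zeta'$ be a test function equal to 1 near ${\rm supp}\,\zeta$. Then $\zeta a(\Phi_j)\to\zeta a(\Phi)$ and $\zeta'v_j\to\zeta'v$ in $C^\gamma$. Since $\gamma>\frac12$, they also converge in the Sobolev space $H^{1/2}(\R^8)$. Plancherel's formula gives
$$\Big|\int w\,\partial_kv\,dx\Big|\le\|w\|_{H^{1/2}}\|v\|_{H^{1/2}}.$$
Hence the Lee forms of $\Phi_j$ converge as distributions to the Lee form of $\Phi$, which is therefore $\alpha$.

So the set in question is closed. It has no interior points, because $e^{4tf}\Phi$ has Lee form $\alpha+4t\,df$ and tends to $\Phi$ as $t\to0$. \qed

\section{Solutions to the Killing spinor equations in dimension 8}

We first determine the manifolds which carry a solution.

\begin{thm}\label{top}
For a spin 8-manifold $M$ the following conditions are equivalent:

a) equation (\ref{ks1}) has a non-trivial solution for some metric and some torsion 3-form;

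b) $M$ carries a balanced $Spin(7)$ structure, for one of its orientations;

c) for every function $\Psi$, equations (\ref{ks1}), (\ref{ks2}) have a non-trivial solution with dilaton $\Psi$ and complete metric;

d) $M$ is non-compact, or $M$ is compact and $(p_1^2-4p_2)[M]=\pm8\chi(M)$.
\end{thm}
{\bf Proof.} Each of a), b), c) implies that $S_+$ or $S_-$ has a nowhere vanishing section. This property is equivalent to d). For compact $M$ the equivalence is proved in \cite[Chapter IV, \S10]{LM}. For non-compact $M$ the only obstruction lies in $H^8(M;\mathbb Z)=0$.

Conversely, such a section and a complete metric $g$ define a $Spin(7)$ structure. Apply Theorem \ref{main} i) with $\alpha=0$ or $\alpha=-\frac{12}7d\Psi$, in a strong neighbourhood so small that $g'\ge\frac12g$. Then $g'$ is complete, and we obtain a), b) and c). \qed

\medskip\noindent{\bf Examples.} Condition d) holds for $S^1\times N$, where $N$ is any compact spin 7-manifold, and for $S^3\times S^5$. It also holds for $\mathbb HP^2$, where $p_1^2=4$, $p_2=7$ and $\chi=3$. All these manifolds carry balanced structures in every homotopy class of $Spin(7)$ structures.

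\subsection{Proof of Theorem \ref{main} part iii)}

For a balanced structure $(g_0,\Phi_0)$, Theorem \ref{iv} gives
\begin{equation}\label{bal}
Scal^{g_0}=-\frac1{12}\|\delta\Phi_0\|^2\le0.
\end{equation}
The right hand side vanishes identically only if $\Phi_0$ is parallel.

Consider a solution with metric $g$ and $Scal^g\ge0$. By (\ref{ks}), it is conformal to a balanced structure, say $g=w^{2/3}g_0$ with $w>0$. We integrate the conformal transformation law
$$Scal^g\,w^{5/3}=\frac{14}3\,\triangle^{g_0}w+Scal^{g_0}\,w$$
with respect to $g_0$. Together with (\ref{bal}), this shows that $Scal^g=0$ and that $\Phi_0$ is parallel. So the condition is necessary.

A parallel structure with constant dilaton is a solution with $s\equiv0$. It remains to treat a function $s$ which is negative somewhere. After a conformal change we may assume $d\Phi\ne0$. A uniform limit of closed forms is closed, so part i) provides a balanced structure $(g_0,\Phi_0)$ which is not parallel. By (\ref{bal}), its total scalar curvature is negative. Hence the lowest eigenvalue of its conformal Laplacian is negative.

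Kazdan and Warner \cite{KW} proved that, for such a metric on a compact manifold of dimension at least 3, every smooth function which is negative somewhere is the scalar curvature of $\varphi^*(e^{2f}g_0)$, for some function $f$ and some diffeomorphism $\varphi$. We apply this to $s$. The structure $\varphi^*(e^{4f}\Phi_0)$ has Lee form $4\,d(f\circ\varphi)$. By (\ref{ks}), it is a solution with dilaton $-\frac73f\circ\varphi$ and scalar curvature $s$. The proof of Theorem \ref{main} is complete. \qed

\section{Harmonic spinors in dimensions 4 and 5}

Theorem \ref{approx} and Lemma \ref{fix} are not specific to dimension 8, and we close with a second application.

\begin{thm}\label{harm}
Every compact spin manifold of dimension 4 or 5 admits a Riemannian metric with a non-trivial harmonic spinor.
\end{thm}
{\bf Proof.} In each case we find a metric $g$, a 3-form $H_0$ and a spinor $\psi_0\ne0$ in the kernel of $P=D^g+H_0\cdot$. We then argue as in Section 5.1.

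\medskip
\emph{Dimension 4.} The real bundles $S_\pm$ have rank 4. On $S_+$ a 3-form acts, up to sign, as its Hodge dual. Hence $H\mapsto H\cdot\psi$ is an isomorphism $\Lambda^3\to S_-$ whenever $0\ne\psi\in S_+$.

Take a section of $S_+$ transverse to the zero section. Identifying spinor bundles as in Section 3, we may choose $g$ flat near its finitely many zeros. Near a zero, let $x_1,\dots,x_4$ be Euclidean coordinates centred there, and let $w\in S_+$ be a parallel unit spinor. The spinors $w$ and $e_k\cdot e_1\cdot w$, $k=2,3,4$, form a basis of $S_+$. The section
$$a_1x_1w+\sum_{k=2}^4a_kx_k\,e_k\cdot e_1\cdot w$$
is harmonic when $a_1=a_2+a_3+a_4$. The choices $(3,1,1,1)$ and $(1,1,1,-1)$ give non-degenerate zeros of opposite degrees. By Hopf's degree theorem, we can replace our section near each zero by the model of the same degree, without creating new zeros.

We obtain a section $\psi_0$ with finitely many zeros, which is harmonic near them. Away from the zeros, $H_0\cdot\psi_0=-D^g\psi_0$ defines a 3-form $H_0$. It vanishes near the zeros, so it extends smoothly, and $P\psi_0=0$.

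An element of $\ker P^*$ which is $L^2$-orthogonal to $H\cdot\psi_0$ for all 3-forms $H$ vanishes wherever $\psi_0\neq0$, hence everywhere. So finitely many sections $H_i\cdot\psi_0$ form a basis of a complement to the image of $P:W^{1,p}(S_+)\to L^p(S_-)$. Apply Theorem \ref{approx} to $H_0+\sum b_iH_i$, and Lemma \ref{fix} with $Q_b=D_{A_b}$ and $F=0$. We get a non-zero solution of $D_{A_b}\psi=0$.

\medskip
\emph{Dimension 5.} The real spinor bundle $S$ has rank 8. The volume element acts as a parallel orthogonal complex structure $J$, which commutes with Clifford multiplication. The group $Spin(5)=Sp(2)$ is transitive on unit spinors, so $\Lambda^2\cdot\psi=\psi^\perp$ for $\psi\ne0$. Since $\Lambda^3$ acts as $J\Lambda^2$, we have
\begin{equation}\label{five}
\Lambda^3\cdot\psi=(J\psi)^\perp.
\end{equation}
Define a vector field by $g(X_\psi,Y)=\langle Y\cdot\psi,J\psi\rangle$. Differentiation gives
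\begin{equation}\label{div}
{\rm div}\,X_\psi=2\langle D^g\psi,J\psi\rangle.
\end{equation}
On unit spheres the quadratic map $\psi\mapsto X_\psi$ is the Hopf fibration $S^7\to S^4$. So it makes the non-zero spinors a fibre bundle over the non-zero vectors.

Fix any metric $g$. As $8>5$, there is a nowhere vanishing spinor $\psi$. We use the following theorem of Gromov and Asimov (see \cite{As,EM}): on a compact manifold of dimension at least 4 with a volume form, a nowhere vanishing vector field is homotopic, through such fields, to a divergence-free one. Lifting this homotopy of $X_\psi$, we obtain a smooth nowhere vanishing spinor $\psi_0$ with ${\rm div}\,X_{\psi_0}=0$. By (\ref{five}) and (\ref{div}), there is a smooth 3-form $H_0$ with $P\psi_0=0$.

The operator $P$ is formally self-adjoint and commutes with $J$. Let $\eta\in\ker P$ be $L^2$-orthogonal to all $H\cdot\psi_0$. Then $\eta=fJ\psi_0$ by (\ref{five}), and $0=P\eta=df\cdot J\psi_0$ shows that $f$ is constant. Hence the hypothesis of Lemma \ref{fix} holds with $F=\R J\psi_0$ and suitable $L_i=H_i\cdot$.

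Together with Theorem \ref{approx}, the lemma gives $A$ with $\det A=1$, a number $t$, and a smooth spinor $\psi$ arbitrarily close to $\psi_0$, such that $D_A\psi=tJ\psi_0$. Integrating (\ref{div}) for the metric $g_A$, we find
$$0=\int_M\langle D_A\psi,J\psi\rangle\,dVol=t\int_M\langle\psi_0,\psi\rangle\,dVol.$$
The last integral is positive. So $t=0$, and $\psi$ is harmonic for $g_A$. \qed

Combining this with \cite{Ba} for $n=3$ and \cite{CSS} for $n\ge6$, we obtain the conjecture of B\"ar and Dahl.

\begin{co}
Every compact spin manifold of dimension $n\ge3$ admits a metric with a non-trivial harmonic spinor.
\end{co}

\end{document}
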